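\documentclass{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qp}{\bar{\mathbb{Q}}_p}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\LS}{\mathrm{LocSys}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Dmod}{\mathrm{Dmod}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\Cl}{\mathsf{C}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
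\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Geometric origin for Hilbert modular forms]{Geometric origin for tensor products of Hilbert modular forms of parallel weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fontaine--Mazur conjecture, Hilbert modular forms, spin representations, geometric Langlands correspondence}
\subjclass[2020]{Primary 11F41, 11F80; Secondary 11G18, 14D24}

\begin{abstract}
Let $F$ be a totally real field of even degree. If a Hilbert newform over $F$ has parallel weight two and is a principal series at every finite place, its Galois representation is not known in general to come from geometry. We prove that the tensor product of the Galois representations of all newforms of parallel weight two, trivial character and a given level, taken up to unramified quadratic twist, does come from geometry. Over real quadratic fields we prove a finer statement. These are new cases of the Fontaine--Mazur conjecture. We do not obtain the conjecture for each newform separately.

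The tensor product occurs in the spin representation of the cohomology of a quaternionic Shimura surface. We realize it by deforming to a Fermat surface, and we follow the spin representation along the deformation with the spectral action of geometric Langlands theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Geometric origin}
Let $F$ be a totally real field of degree $d$, and let $p$ be a prime. We say that a representation of $\Gal_F$ over $\Qp$ \emph{comes from geometry} if it is a subquotient of a finite sum of representations $H^i(X_{\bar\QQ},\Qp)(j)$, with $X$ smooth and projective over $F$. Two things are predicted for an irreducible $\rho:\Gal_F\to\GL_2(\Qp)$ which is finitely ramified and de Rham: it is automorphic, and it comes from geometry (\cite{FM95}).

There has been much recent progress on the first prediction. Jiang proved that an irreducible de Rham representation occurring in the completed cohomology of Hilbert modular varieties is modular, first in regular parallel weights (\cite{Jia26a}) and then in all regular weights (\cite{Jia26b}). New potential modularity and modularity lifting theorems are proved in \cite{Tho26} and \cite{Die26}.

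To pass to the second prediction, one looks for the representation $\rho_f$ of a Hilbert newform $f$ of weights $\ge 2$ in a Shimura variety. This succeeds if $d$ is odd or $f$ is a discrete series at a finite place (\cite{Car86}), and also if some weight is larger than $2$ (\cite{BR93}). One case is left over, and it is also left over in \cite[\S1]{Tho26}: $d$ is even, $f$ has parallel weight two, and $f$ is a principal series at all finite places. Here the cohomology of Shimura varieties supplies constructions of even degree, such as $\mathrm{Sym}^2\rho_f$ and the tensor product of two Galois conjugates of $\rho_f$. For $f$ with rational eigenvalues, Blasius \cite{Bla04} obtains the expected elliptic curve assuming that Hodge classes are absolutely Hodge. In examples, the abelian variety can be found by computation (\cite{DK16}).

Our main result concerns a construction which has degree one in each form. Let $\Xi$ be the group of characters $\Gal_F\to\{\pm1\}$ which are unramified at all finite places. For a non-zero ideal $\fn\subset\mathcal O_F$, the group $\Xi$ acts by twisting on the non-CM cuspidal newforms of parallel weight two, trivial character and level exactly $\fn$. Let $\cN(\fn)$ be a set of representatives for the orbits.

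\begin{thm}\label{thmMain}
Assume that $d$ is even. For every $\fn$, the representation
\[
R_\fn:=\bigotimes_{f\in\cN(\fn)}\rho_f
\]
of $\Gal_F$ comes from geometry.
\end{thm}

\begin{cor}\label{corMain}
Let $f\in\cN(\fn)$. If $\rho_g$ comes from geometry for every other $g\in\cN(\fn)$, then so does $\rho_f$.
\end{cor}

When $F$ is real quadratic with conjugation $c$, the product $\rho_f\otimes\rho_{f^c}$ already occurs in the Hilbert modular surface. In level one we can do better, and keep only one member of each such pair.

\begin{thm}\label{thmQuad}
Let $F$ be real quadratic, and let $c$ act on $\cN(\mathcal O_F)$ through its action on the $\Xi$-orbits. Let $\cN'\subset\cN(\mathcal O_F)$ consist of one element from each $c$-orbit of size two. Then $\bigotimes_{f\in\cN'}\rho_f$ comes from geometry. In particular, if $\cN'=\{f\}$, then $\rho_f$ comes from geometry.
\end{thm}

\begin{rmk}
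These results fall short of the statement one really wants, namely that every $\rho_f$ comes from geometry. They also produce no abelian variety. The proof deforms a Shimura surface, and the Hecke correspondences do not follow the deformation. For this reason we cannot separate the forms of a given level.
\end{rmk}

\begin{rmk}
Theorem \ref{thmMain} is not a formal consequence of the constructions of even degree. For example, let $F$ be quartic with Galois closure of group $S_4$, and let $f\in\cN(\mathcal O_F)$ be such that the projective representation of $\rho_f$ does not extend to $\Gal_\QQ$. Consider the joint algebraic monodromy group of all Galois conjugates of all the $\rho_g$, $g\in\cN(\mathcal O_F)$. By Goursat's lemma, it contains the element which is $-1$ on the conjugates of $\rho_f$ and $1$ on the others. This element is trivial on every construction which has even degree in each form, and it is $-1$ on $R_{\mathcal O_F}$.
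\end{rmk}

\subsection{Strategy}
Since $d$ is even, all the forms in question occur on a quaternionic Shimura \emph{surface}. The form $f$ contributes to its $H^2$ a four-dimensional orthogonal representation $\rho_f\otimes\rho_f'$, where $\rho_f'$ is a Galois conjugate of $\rho_f$. Up to twist, the two half-spin representations are $\rho_f$ and $\rho'_f$. Spin representations turn orthogonal sums into tensor products. Thus the theorems reduce to showing that the spin representation of the whole $H^2$ of a surface comes from geometry up to twist (Proposition \ref{propSurface}).

This is an instance of the lifting problem for motives raised by Serre \cite{Ser94} and studied by Patrikis \cite{Pat19}. For K3 surfaces it is solved by the Kuga--Satake construction, and we follow Deligne \cite{Del72} in using a family with large monodromy. A surface is birational to a mildly singular limit of smooth surfaces in $\PP^3$, and among the latter is the Fermat surface, for which the problem is trivial.

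When $p_g>1$ there is no Kuga--Satake abelian scheme to carry the spin representation along the family. We replace it by a sheaf on the stack of bundles on the base curve. A high symmetric power of a de Rham complex is a perfect complex on the stack of $\Spin(n)$-local systems which is supported only at the spin lifts of the given orthogonal local system. Its spectral action uses only the orthogonal local system, and so preserves geometric origin. One further Hecke functor then exhibits a spin lift.

The symmetric power is modelled on Deligne's vanishing theorem and on the averaging functors of \cite{FGV02}. The use of the spectral action to prove that a local system has geometric origin is due to F\ae rgeman \cite{Fae24}, who treated rigid local systems.

\subsection{Organization of the paper}
In Section \ref{secGerms}, we set up the formal properties of spin representations of Galois groups. In Section \ref{secGL}, we prove the result on local systems over a complex curve. In Section \ref{secSurfaces}, we treat surfaces over number fields. In Section \ref{secHilbert}, we specialize to Shimura surfaces and prove the results stated above.

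\subsection{Notation}
We fix $F\subset\bar\QQ\subset\CC$ and an isomorphism $\iota:\Qp\cong\CC$. Newforms have complex coefficients, and $\rho_f$ is defined using $\iota$. We normalize it so that $\det\rho_f=\Qp(-1)$ for $f\in\cN(\fn)$. For a variety $X$ over a field, $H^i(X)$ denotes the \'etale cohomology of the geometric fibre with coefficients in $\Qp$. If $\sigma$ is a local system with structure group $H$ and $W$ is a representation of $H$, then $\sigma_W$ denotes the associated linear local system.

\section{Spin representations of Galois groups}\label{secGerms}

Throughout this section, $k$ is a finitely generated field of characteristic zero. Our questions are insensitive to finite extensions of $k$, and we build this into the definitions.

\subsection{Motivic germs}
A \emph{germ} over $k$ is a continuous finite-dimensional $\Qp$-representation of an open subgroup of $\Gal_k$, considered up to shrinking the subgroup. Germs have finite length. We write $U\sim U'$ if $U$ and $U'$ have the same Jordan--H\"older factors with multiplicities. Equivalently, their characters agree near the identity.

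\begin{dfn}
A germ is \emph{motivic} if each of its Jordan--H\"older factors is a subquotient of some $H^i(X)(j)$, with $X$ smooth and projective over a finite extension of $k$.
\end{dfn}

Motivic germs are closed under subquotients, extensions, duals and tensor products, and under finitely generated extensions of $k$. We will often use the following \emph{cancellation} property: if $W\neq0$ and $U\otimes W$ are motivic, then so is $U$. Indeed, $U\subset U\otimes W\otimes W^\vee$.

\begin{lem}\label{lemUntwist}
Let $R$ be a semisimple Hodge--Tate representation of $\Gal_F$. Assume that the germ $R\otimes\chi$ is motivic for some germ $\chi$ of rank one. Then $R$ comes from geometry.
\end{lem}

\begin{proof}
We may assume $R\ne0$. The germ $R\otimes\chi$ is semisimple and motivic, hence Hodge--Tate. Therefore $\chi\subset R^\vee\otimes R\otimes\chi$ is Hodge--Tate, and it is attached to an algebraic Hecke character (\cite[Ch.~III]{Ser68}). Such a character is motivic (\cite[Ch.~I]{Sch88}), so the germ of $R$ is motivic. Since $R$ is semisimple, $R|_{\Gal_K}$ comes from geometry for some finite $K/F$. Finally, $R$ embeds in the induction of $R|_{\Gal_K}$, and the induction of $H^i(X)$ from $K$ to $F$ is the cohomology of $X$ viewed over $F$.
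\end{proof}

Let $C$ be a smooth projective connected curve over $k$, and let $x$ be a closed point. Let $U$ be a germ over $k(C)$ on which an open subgroup of the inertia group at $x$ acts unipotently. Restrict $U$ to a small open subgroup of the decomposition group and semisimplify. Inertia then acts trivially, and we obtain a semisimple germ $\spe_xU$ over $k$. This operation commutes with tensor products.

\begin{lem}\label{lemSpec}
If $U$ is a motivic germ over $k(C)$, then $\spe_xU$ is defined and motivic.
\end{lem}

\begin{proof}
It suffices to treat $U=H^i(X)$. After a finite extension, $X$ has a projective strictly semistable model at $x$ (\cite{KKMS73}). The weight spectral sequence (\cite{RZ82}) is equivariant for the decomposition group. Its first page consists of Tate twists of cohomology groups of the closed strata of the special fibre, which are smooth and projective, and inertia acts trivially on this page.
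\end{proof}

\subsection{Liftable germs}
Let $V$ be an \emph{orthogonal} germ of dimension $n$, that is, a germ preserving a non-degenerate quadratic form. The map $\Spin(V)\to\mathrm O(V)$ is an isomorphism on small $p$-adic neighbourhoods of the identity. Hence $V$ lifts uniquely, as a germ, to $\Spin(V)$. We write $\Cl(V)$ for the resulting germ on the Clifford algebra of $V$, with $\Spin(V)$ acting by left multiplication. It is a sum of spin or half-spin representations.

A computation on a maximal torus shows that, for $g$ near the identity,
\begin{equation}\label{eqChar}
\mathrm{Tr}(g\mid\Cl(V))=2^n\det\Bigl(\frac{1+g}{2}\Bigm|V\Bigr)^{1/2},
\end{equation}
where the square root is the one near $1$. The semisimplification of an orthogonal germ is again orthogonal. By (\ref{eqChar}), $V\sim V'$ implies $\Cl(V)\sim\Cl(V')$. Moreover,
\[
\Cl(V\oplus V')\sim\Cl(V)\otimes\Cl(V'),\qquad \spe_x\Cl(V)\sim\Cl(\spe_xV),
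\]
the second relation holding whenever $\spe_xV$ is defined.

\begin{dfn}
A motivic orthogonal germ $V$ is \emph{liftable} if $\Cl(V)\otimes\chi$ is motivic for some germ $\chi$ of rank one.
\end{dfn}

This property depends only on the Jordan--H\"older factors of $V$.

\begin{lem}\label{lemLift}
Let $V$ and $V'$ be motivic orthogonal germs.
\begin{enumerate}
\item If $\Cl(V)\otimes\chi$ has a non-zero motivic subquotient, then $V$ is liftable.
\item If two of $V$, $V'$, $V\oplus V'$ are liftable, then so is the third.
\item If $V\sim U\oplus U^\vee$, or if all Jordan--H\"older factors of $V$ have rank one, then $V$ is liftable.
\item If $V$ is a liftable germ over $k(C)$, then $\spe_xV$ is liftable.
\item If $V$ is a germ over $k$ which becomes liftable over a finitely generated extension of $k$, then $V$ is liftable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The representation $\Cl(V)^\vee\otimes\Cl(V)$ factors through $\SO(V)$. It is therefore a summand of a sum of tensor powers of $V$, and it is motivic. Let $U$ be a non-zero motivic subquotient of $\Cl(V)\otimes\chi$. Then $U^\vee\otimes\Cl(V)\otimes\chi$ is a subquotient of $\Cl(V)^\vee\otimes\Cl(V)$, and we cancel $U^\vee$.

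(2) This follows from multiplicativity of $\Cl$ and cancellation.

(3) In the first case, $\Cl(V)$ has the same factors as a sum of copies of $\bigwedge^\bullet U\otimes(\det U)^{-1/2}$. In the second case, the semisimplification of $V$ factors through a torus. In both cases $\Cl(V)$ has a factor of rank one. Twist by its inverse and apply (1).

(4) Suppose that $\Cl(V)\otimes\chi$ is motivic. An open subgroup of inertia acts unipotently on both $\Cl(V)$ and $\Cl(V)\otimes\chi$, hence trivially on $\chi$. By Lemma \ref{lemSpec}, $\Cl(\spe_xV)\otimes\spe_x\chi$ is motivic.

(5) The extension is finite over some $k(t_1,\dots,t_s)$. Apply (4) to the variables one at a time.
\end{proof}

\section{Spin local systems on a curve}\label{secGL}

In this section we work over $\CC$, and we identify regular holonomic $D$-modules with perverse sheaves. In \S\ref{subsecInputs} we state the results that we use, and in \S\ref{subsecSpin} we prove Proposition \ref{propGL}.

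\subsection{Results from geometric Langlands theory}\label{subsecInputs}
We call a bounded regular holonomic complex on a variety \emph{geometric} if its simple perverse constituents are of geometric origin in the sense of \cite[6.2.4]{BBD82}. This class is closed under cones, direct summands and the six operations, and it contains the local systems with finite monodromy. Being geometric is local for the smooth topology, so it makes sense on algebraic stacks locally of finite type. An irreducible geometric local system is, on a dense open subset, a direct summand of $R^i\pi_*\CC$ for a smooth projective morphism $\pi$ (see \cite[\S7]{Sai06}).

Let $C$ be a smooth projective connected curve of genus $g$, and let $n\ge3$. Let $\LS$ be the derived stack of de Rham $\Spin(n)$-local systems on $C$. It is quasi-smooth and of finite type. Let $\Bun$ be the stack of bundles on $C$ under the Langlands dual group of $\Spin(n)$. A representation $W$ of $\Spin(n)$ gives a universal family
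\[
\cE_W\in\QCoh(\LS)\otimes\Dmod(C),
\]
with fibre $z_W$ at a point $z$. It also gives a Hecke functor $H_W:\Dmod(\Bun)\to\Dmod(\Bun\times C)$. The functor $H_W$ is built from a pull-back, a tensor product with intersection complexes, and a proper push-forward. Hence it preserves geometric complexes.

\begin{thm}\label{thmGL}
\leavevmode
\begin{enumerate}
\item \textup{(\cite[\S4.5]{Gai15})} There is an action $\star$ of the monoidal category $\QCoh(\LS)$ on $\Dmod(\Bun)$ such that, for every $W$, the functor $H_W$ is the action of $\cE_W$.
\item \textup{(\cite{GR24} and \cite{AGKRRV}; see also \cite{FR22})} Let $\sigma\in\LS(\CC)$ be irreducible. There is a non-zero $A\in\Dmod(\Bun)$, bounded and holonomic on every open substack of finite type, such that $\mathcal F\star A\cong\mathcal F|_\sigma\otimes A$ for all $\mathcal F\in\QCoh(\LS)$.
\end{enumerate}
\end{thm}

\subsection{Lifting to the spin group}\label{subsecSpin}
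Let $V$ be the standard $n$-dimensional representation of $\Spin(n)$, and let $\Cl$ be its Clifford algebra with the left action.

\begin{prop}\label{propGL}
Let $\sigma$ be a $\Spin(n)$-local system on $C$ with Zariski dense monodromy. If $\sigma_V$ is geometric, then $\sigma_S$ is geometric for some irreducible summand $S$ of $\Cl$.
\end{prop}

\begin{proof}
(1) \emph{A perfect complex with finite support.} Let
\[
Z:=\{z\in\LS(\CC):z_V\cong\sigma_V\}.
\]
Since $\sigma_V$ is irreducible, it has only one invariant quadratic form up to scalar. So every $z\in Z$ induces the same $\mathrm O(n)$-local system as $\sigma$. Thus $z$ is obtained from $\sigma$ by twisting with a $\{\pm1\}$-local system $\eta$, possibly after conjugating by an element of $\mathrm{Pin}(n)$. It follows that $Z$ has finitely many points, that each has a finite automorphism group, and that
\begin{equation}\label{eqTwist}
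z_\Cl\cong\sigma_\Cl\otimes\eta.
\end{equation}

Consider the perfect complex
\[
\cK:=R\Gamma_{\mathrm{dR}}(C,\cE_V\otimes\sigma_V^\vee)\in\QCoh(\LS),
\]
normalized so that its fibre at $z$ is $H^\bullet(C,z_V\otimes\sigma_V^\vee)$ in degrees $0,1,2$. Put $r:=n^2(2g-2)$, and let $\cQ$ be the summand of $\cK^{\otimes(r+1)}$ on which the symmetric group acts trivially. Its fibres are graded symmetric powers.

If $z\notin Z$, then $H^0$ and $H^2$ vanish, because $\sigma_V$ is irreducible and has the same rank as $z_V$. So $H^1$ has dimension $r$, and the fibre of $\cQ$ is a shift of $\bigwedge^{r+1}H^1=0$. If $z\in Z$, then the fibre contains $\mathrm{Sym}^{r+1}H^0\ne0$. Hence $\cQ$ is a perfect complex with support $Z$.

As $\LS$ is quasi-smooth, $\cQ$ is bounded with coherent cohomology. Each cohomology sheaf has a finite filtration whose graded pieces come from representations of the finite groups $\mathrm{Aut}(z)$, $z\in Z$. Let $\mathcal O_z$ be the push-forward of $\CC$ along $z:\mathrm{Spec}\,\CC\to\LS$; it corresponds to the regular representation. We conclude that $\cQ$ lies in the thick subcategory generated by the $\mathcal O_z$, $z\in Z$.

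(2) \emph{A non-zero geometric complex.} Let $A$ be as in Theorem \ref{thmGL} (2). Since $A$ is holonomic and non-zero, there is a point $y:\mathrm{Spec}\,\CC\to\Bun$ with $y^!A\neq0$. The complex $\delta:=y_!\CC$ is geometric. Put
\[
M:=\cQ\star\delta .
\]
Since $\cQ$ is dualizable,
\[
R\Hom(M,A)\cong R\Hom(\delta,\cQ^\vee\star A)\cong\cQ^\vee|_\sigma\otimes y^!A\neq0 .
\]
So $M\ne0$. Up to a shift, the functor $\cK\star(-)$ is obtained by applying $H_V$, tensoring with $\sigma_V^\vee$, and pushing forward along $C$. Since $\sigma_V$ is geometric, this functor preserves geometric complexes. Now $M$ is a summand of $\cK^{\otimes(r+1)}\star\delta$, so $M$ is geometric.

(3) \emph{The spin Hecke functor.} The complex $H_\Cl(M)$ on $\Bun\times C$ is geometric. Its fibre at $x\in C$ is a shift of $\cE_{\Cl,x}\star M$. This is non-zero, because the structure sheaf is a summand of $\cE_{\Cl,x}^\vee\otimes\cE_{\Cl,x}$. We can therefore choose $y'\in\Bun(\CC)$ such that the $!$-restriction $N$ of $H_\Cl(M)$ to $\{y'\}\times C$ is a non-zero geometric complex on $C$.

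On the other hand, $H_\Cl(M)=(\cE_\Cl\otimes\cQ)\star\delta$, and $\cE_\Cl\otimes\mathcal O_z\cong\mathcal O_z\boxtimes z_\Cl$ by the projection formula. By (1), $H_\Cl(M)$ lies in the thick subcategory generated by the objects $(\mathcal O_z\star\delta)\boxtimes z_\Cl$. Hence $N$ lies in the thick subcategory generated by objects $P\otimes z_\Cl$, with $z\in Z$ and $P$ a complex of vector spaces. So every simple constituent of $N$ is a constituent of some $z_\Cl$.

By (\ref{eqTwist}) and density of the monodromy, such a constituent has the form $\sigma_S\otimes\eta$, with $S$ an irreducible summand of $\Cl$. Since $N\neq0$, one of these is geometric. As $\eta$ has finite monodromy, $\sigma_S$ is geometric.
\end{proof}

\section{The second cohomology of a surface}\label{secSurfaces}

We first show that liftability spreads from one fibre of a suitable family to its generic fibre. We then reach an arbitrary surface by degeneration.

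\subsection{Deformation}

\begin{prop}\label{propDeform}
Let $k$ be finitely generated over $\QQ$, and let $C$ be a smooth projective geometrically connected curve over $k$. Let $V$ be an orthogonal representation of $\Gal_{k(C)}$ of dimension at least $3$, which is a summand of $H^i(\mathcal X)(j)$ for a smooth projective $\mathcal X$ over $k(C)$. Assume that
\begin{enumerate}
\item the inertia group at every closed point of $C$ acts on $V$ through a finite group;
\item the Zariski closure of the geometric monodromy group contains $\SO(V)$;
\item $\spe_xV$ is liftable for some closed point $x$.
\end{enumerate}
Then $V$ is liftable.
\end{prop}

\begin{proof}
Replace $k(C)$ by a finite extension, and $k$ by its field of constants. We may then assume that the image of $\Gal_{k(C)}$ is torsion-free and lifts isomorphically to $\Spin(V)$. By (1), the lift is unramified on all of $C$.

Choose an embedding $k\subset\CC$. Using $\iota$, we obtain a $\Spin(n)$-local system $\sigma$ on $C_\CC$. Its monodromy is Zariski dense by (2), and $\sigma_V$ is geometric. Apply Proposition \ref{propGL} and the comparison of singular and \'etale cohomology. We find an irreducible $\Spin(V)$-summand $S\subset\Cl(V)$ and a smooth projective variety $\mathcal Y$ over $\CC(C)$, such that $S$ embeds in some $H:=H^a(\mathcal Y)$ as a representation of $\Gal_{\CC(C)}$.

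By Lemma \ref{lemLift} (5), we may enlarge $k$ inside $\CC$ so that $\mathcal Y$ is defined over $k(C)$. Put $\Delta:=\Gal_{\bar k(C)}$ and
\[
W:=\Hom_\Delta(S,H)\neq0 .
\]
This is a representation of $\Gal_{k(C)}/\Delta=\Gal_k$. Since $S$ is irreducible under $\Delta$, evaluation gives a $\Gal_{k(C)}$-equivariant injection $S\otimes W\hookrightarrow H$. Thus $S\otimes W$ is motivic over $k(C)$.

By Lemma \ref{lemSpec}, $\spe_xS\otimes W$ is motivic over $k$. By (3), there is a germ $\chi$ of rank one over $k$ such that $\spe_xS\otimes\chi$ is motivic. Cancelling it shows that $W\otimes\chi^{-1}$ is motivic. Cancelling $W\otimes\chi^{-1}$ from $S\otimes W$ shows in turn that $S\otimes\chi$ is motivic. We conclude by Lemma \ref{lemLift} (1).
\end{proof}

Let $e\ge4$, and let $P$ be the projective space of surfaces of degree $e$ in $\PP^3$.

\begin{cor}\label{corLine}
Let $L\subset P$ be a line over a number field $K$ whose generic member $X_\eta$ is smooth. Then $H^2(X_\eta)(1)$ is a liftable germ over $K(L)$.
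\end{cor}

\begin{proof}
Let $V$ be the primitive part of $H^2(1)$ of the generic surface over $\QQ(P)$. We first show that $V$ is liftable. Let $o\in P$ be the Fermat surface, let $k$ be the function field of the space of lines through $o$, and let $C$ be the generic such line. Then $k(C)=\QQ(P)$.

Since $o$ does not lie on the discriminant hypersurface, $C$ meets the latter transversally at smooth points. By the Picard--Lefschetz formula in even dimension, the local monodromies are reflections. The geometric monodromy group along $C$ equals that of the universal family. By \cite{Bea86}, this group has finite index in the orthogonal group of the primitive lattice. The lattice is indefinite for $e\ge4$, so the Zariski closure contains $\SO(V)$.

The primitive cohomology of the Fermat surface is a sum of distinct characters of the diagonal group $\mu_e^4$. Hence $\spe_oV$ is a sum of germs of rank one, and it is liftable by Lemma \ref{lemLift} (3). Proposition \ref{propDeform} shows that $V$ is liftable.

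Now choose affine coordinates $t_1,\dots,t_m$ on $P_K$ in which $L$ is the $t_1$-axis. Specialize successively at $t_m=0,\dots,t_2=0$. The generic member of each intermediate subspace is smooth. By smooth proper base change and Lemma \ref{lemLift} (4), the primitive part of $H^2(X_\eta)(1)$ is liftable. The hyperplane class adds a trivial germ.
\end{proof}

\subsection{Degeneration}
We use two known facts.

\begin{enumerate}
\item[(a)] Embed a smooth projective connected surface by a sufficiently ample line bundle. A general projection to $\PP^3$ maps it birationally onto a surface with only ordinary singularities, and these are Du Bois (\cite{Doh08}).
\item[(b)] Consider a flat projective family over a disc, smooth away from the origin, whose special fibre $X_0$ is Du Bois. Then the morphism of mixed Hodge structures $H^i(X_0)\to H^i_{\lim}$ is an isomorphism on $\mathrm{gr}^0_F$ (\cite{Ste81}).
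\end{enumerate}

\begin{prop}\label{propSurface}
For every smooth projective surface $X$ over a number field, the germ $H^2(X)(1)$ is liftable.
\end{prop}

\begin{proof}
We extend the number field freely, and we may assume that $X$ is geometrically connected. Let $X_0\subset\PP^3$ be as in (a), of degree $e\geq4$. Let $L\subset P$ be a line through $X_0$ and a smooth surface. By Corollary \ref{corLine} and Lemma \ref{lemLift} (4), the germ
\[
V:=\spe_{[X_0]}\bigl(H^2(X_\eta)(1)\bigr)
\]
is liftable.

After a base change, choose a projective strictly semistable model which dominates the pencil near $[X_0]$. Let $Y_1,\dots,Y_s$ be the components of its special fibre. The pencil is smooth along a dense open subset of $X_0$, so we may assume that $Y_1$ is birational to $X$. Write $Y^{(a)}$ for the disjoint union of the $a$-fold intersections of the $Y_i$. By the weight spectral sequence, in both the \'etale and the Hodge realization, the weight two part of $H^2_{\lim}$ is the middle cohomology of
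\begin{equation}\label{eqWSS}
H^0(Y^{(2)})(-1)\longrightarrow H^2(Y^{(1)})\oplus H^0(Y^{(3)})(-1)\longrightarrow H^2(Y^{(2)}).
\end{equation}
All the terms other than $H^2(Y^{(1)})$ are of Tate type. Therefore, by (b),
\[
\sum_ip_g(Y_i)=h^{0,2}(H^2_{\lim})=h^{0,2}(H^2(X_0))\le p_g(X).
\]
The inequality holds because $\mathrm{gr}^W_2H^2(X_0)$ injects into $H^2(X)$. Since $p_g(Y_1)=p_g(X)$, we get $p_g(Y_i)=0$ for $i\ne1$. By the Lefschetz theorem on $(1,1)$-classes, the germ $H^2(Y_i)(1)$ is then trivial for $i\neq1$.

The germ $V$ is semisimple and orthogonal, and its factors are pure. So $V=V_0\oplus U\oplus U^\vee$, where $V_0$ is the part of weight zero and $U$ is the part of positive weight. By Lemma \ref{lemLift} (2) and (3), $V_0$ is liftable. By (\ref{eqWSS}), the germs $V_0$ and $H^2(Y_1)(1)$ have the same non-trivial factors with multiplicities. So do $H^2(Y_1)(1)$ and $H^2(X)(1)$, since the two surfaces are birational. Trivial germs are liftable, so one more application of Lemma \ref{lemLift} (2) finishes the proof.
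\end{proof}

\section{Application to Hilbert modular forms}\label{secHilbert}

In this section $d$ is even. We describe the cohomology of a connected quaternionic Shimura surface and apply Proposition \ref{propSurface} to it.

\subsection{Quaternionic Shimura surfaces}
Let $\tau$ be the fixed embedding of $F$, and let $\tau'\neq\tau$ be another one. Since $d$ is even, there is a quaternion algebra $B$ over $F$ ramified exactly at the real places other than $\tau$ and $\tau'$. Let $Y$ be the Shimura surface of level $K_0(\fn)$ for the adjoint group $\mathrm{Res}_{F/\QQ}(B^\times/F^\times)$. When $d=2$, we take the minimal compactification. Then $Y$ is a normal projective surface. The reduced norm identifies its set of geometric components with the dual group of $\Xi$.

For a newform $f$, let $\rho_f'$ be the germ obtained by conjugating $\rho_f$ by an automorphism of $\bar\QQ$ which extends $\tau'$. Put
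\[
V_f:=(\rho_f\otimes\rho'_f)(1).
\]

The intersection cohomology of $Y$ has the following description (\cite{BL84}, \cite{Rei97}; see \cite[\S5]{Nek18}). Under the Hecke algebra, $IH^2(Y)(1)$ is the sum of a trivial germ and of pieces $H_f$. Here $f$ runs over the cuspidal newforms of parallel weight two, trivial character and level $\fm\mid\fn$, and
\begin{equation}\label{eqCoh}
H_f\sim V_f^{\oplus a(\fn/\fm)},
\end{equation}
where $a(\mathfrak b)$ is the number of ideals dividing $\mathfrak b$. All such $f$ occur, because $B$ splits at every finite place.

\begin{lem}\label{lemComponent}
Let $Y^0$ be the neutral component of $Y$, and let $X$ be a resolution of $Y^0$ over a number field. Then
\[
H^2(X)(1)\sim T\oplus\bigoplus_{\fm\mid\fn}\ \bigoplus_{f\in\cN(\fm)}V_f^{\oplus a(\fn/\fm)},
\]
where $T$ is an orthogonal sum of germs whose factors have rank one.
\end{lem}

\begin{proof}
The germs $H^2(X)(1)$ and $IH^2(Y^0)(1)$ differ by the classes of the exceptional curves, which are trivial germs.

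Each $\xi\in\Xi$ defines a locally constant function on $Y$. Multiplication by this function commutes with an open subgroup of the Galois group, and it carries $H_f$ onto $H_{f\otimes\xi}$. The average of these operators is the projector onto the cohomology of $Y^0$. If $f$ is not CM, then its stabilizer in $\Xi$ is trivial. So the image of $\bigoplus_\xi H_{f\otimes\xi}$ under this projector is isomorphic to $H_f$. If $f$ is CM, then all factors of the germ $H_f$ have rank one. The lemma now follows from (\ref{eqCoh}).
\end{proof}

The identification $\Spin(4)=\SL_2\times\SL_2$ gives
\begin{equation}\label{eqSpin4}
\Cl(V_f)\sim\bigl(\rho_f(\tfrac12)\oplus\rho_f'(\tfrac12)\bigr)^{\oplus4},
\end{equation}
where $(\tfrac12)$ is the twist by the square root of the germ of the cyclotomic character.

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmMain}]
Let $X$ be as in Lemma \ref{lemComponent}. By Proposition \ref{propSurface} and Lemma \ref{lemLift} (2) and (3), the germ $\bigoplus_{\fm,f}V_f^{\oplus a(\fn/\fm)}$ is liftable. By multiplicativity of $\Cl$ and (\ref{eqSpin4}), a twist of
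\[
R:=\bigotimes_{\fm\mid\fn}R_\fm^{\otimes a(\fn/\fm)}
\]
by a germ of rank one is motivic.

Each $\rho_f$ is irreducible, and it is de Rham (\cite{Ski09}). So $R$ and all the $R_\fm$ are semisimple and Hodge--Tate. By Lemma \ref{lemUntwist}, $R$ comes from geometry.

We now argue by induction on the norm of $\fn$. The factor $R_\fn$ occurs exactly once in $R$, and the other factors are motivic by the inductive hypothesis. By cancellation, the germ of $R_\fn$ is motivic. By Lemma \ref{lemUntwist}, $R_\fn$ comes from geometry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corMain}]
Cancel the other factors from $R_\fn$ and apply Lemma \ref{lemUntwist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmQuad}]
We first show that $\rho_f$ is motivic when $f\in\cN(\mathcal O_F)$ and $f^c$ is a twist of $f$. The projective representation of $\rho_f$ is then invariant under $c$. It has trivial centralizer because $f$ is not CM, so it extends to $\Gal_\QQ$. By Tate's lifting theorem, there is a two-dimensional representation $r$ of $\Gal_\QQ$ with $r|_{\Gal_F}\cong\rho_f\otimes\psi$ for some character $\psi$. After twisting $r$, we may assume that $\det r$ is a finite order twist of $\Qp(-1)$, and then $\psi$ has finite order. The form $f\otimes\psi$ is invariant under $c$. By \cite{Lan80}, it is the base change of an elliptic modular form of weight two. Hence $\rho_f$ is motivic.

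Now take $\fn=\mathcal O_F$. The automorphism $c$ of the Shimura datum induces an involution of $Y$ over a number field. It exchanges the two half-planes, preserves $Y^0$, and carries $H_f$ onto $H_{f^c}$. Let $X'$ be a resolution of the quotient of $Y^0$ by this involution. Up to trivial germs, $H^2(X')(1)$ is the invariant part of $IH^2(Y^0)(1)$.

We compute this part from the decomposition in the proof of Lemma \ref{lemComponent}. An orbit of size two contributes one copy of $V_f$, where $f\in\cN'$ is its chosen member. A fixed element $f$ contributes a germ whose factors are among those of $V_f\cong\mathrm{ad}^0\rho_f\oplus\Qp$. Now $\Cl(\mathrm{ad}^0\rho_f)$ is a sum of copies of $\rho_f(\frac12)$, so this contribution is liftable by the first paragraph. All remaining factors have rank one.

By Proposition \ref{propSurface} applied to $X'$, and Lemma \ref{lemLift}, the germ $\bigoplus_{f\in\cN'}V_f$ is liftable. By (\ref{eqSpin4}), a twist of $\bigotimes_{f\in\cN'}\rho_f$ is motivic. We conclude by Lemma \ref{lemUntwist}.
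\end{proof}

\end{document}
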